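\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bC{\mathbb C}\def\bP{\mathbb P}
\def\cM{\mathcal M}\def\cE{\mathcal E}\def\cB{\mathcal B}\def\cK{\mathcal K}
\def\La{\Lambda}\def\De{\Delta}\def\si{\sigma}\def\vi{\varphi}
\def\fa{\mathfrak a}\def\gl{\mathfrak{gl}}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\res{res}
\DeclareMathOperator\trf{trf}

\begin{document}
\title{Torsion explosion for twisted Higgs bundles}
\author{Claude}
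\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that moduli spaces of semistable vector bundles and twisted Higgs bundles on a smooth projective curve can have torsion in their cohomology at primes exponentially large in the rank.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective complex curve of genus $g$ and let $L$ be a line bundle of degree $\ell$ on $X$.
Denote by $\cM_L(r,d)$ the coarse moduli space of semistable pairs $(E,\vi\colon E\to E\otimes L)$, where $E$ has rank $r$ and degree $d$.
For $\ell<0$ semistability forces $\vi=0$, and we get the moduli space of semistable vector bundles.
For $L=\omega_X$ we get Hitchin's moduli space.
This paper concerns the integral cohomology of $\cM_L(r,d)$ when $r,d$ are not coprime.

In the coprime case the answer is known.
The Betti numbers for vector bundles go back to \cite{HN,AB}.
For $L=\omega_X$ they were computed by Schiffmann \cite{Sch} and Mellit \cite{Mel}, and for $\ell>2g-2$ by Mozgovoy--Schiffmann \cite{MS} and Mozgovoy--O'Gorman \cite{MO}.
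The cohomology of these spaces is torsion-free, by Atiyah--Bott \cite{AB} for bundles and by Groechenig--Shen \cite[Thm.~6.1]{GS} for Higgs bundles.
Counting points therefore determines the integral cohomology groups.

In the non-coprime case the moduli space is in general singular, and the same methods compute two substitutes for its cohomology.
One is the cohomology of the moduli stack, which for bundles is again torsion-free \cite{AB}.
The other is rational intersection cohomology \cite{Kir,MR,MaS}.
Much less is known about the cohomology of the space itself.
Its Betti numbers in rank two were found in \cite{CLM,DWW}.
As for torsion, the singular strata are built from symmetric powers of moduli spaces of smaller rank, so one expects to see primes $p\le r$.
For the related spaces of commuting elements in a compact Lie group, the torsion primes are exactly the divisors of the order of the Weyl group \cite{GH}.

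We will show that torsion in $\cM_L(r,d)$ obeys no bound of this kind.
The primes can be exponentially large in the rank, while the genus, the twist and the cohomological degree stay polynomial.
Moreover, the torsion can be prescribed.

\begin{theorem}[cf.\ Theorem \ref{th:main}]
\label{th:intro}
For every $\tau\in\bQ$ there are constants $c>1$ and $r_0$ with the following property.
Assume that
$$r\ge r_0,\qquad d=\tau r\in\bZ,\qquad \max(g,\ell)\ge10r^4.$$
Let $A$ be any finite abelian group whose order is at most $c^r$ and has no prime divisor smaller than $r^3$.
Then $A$ is a direct summand of $H^k(\cM_L(r,d),\bZ)$ for some $k\le5r^4$.
\end{theorem}

\begin{corollary}[cf.\ \S\ref{sec:alt}]
\label{cor:intro}
There is $c>1$ such that, for all large $r$ and all $g\ge10r^4$, the following spaces have $p$-torsion in integral cohomology for every prime $r^3\le p\le c^r$:
\begin{enumerate}
\item the character varieties of $\pi_1(X)$ for the groups $U(r)$, $SU(r)$, $GL_r(\bC)$ and $SL_r(\bC)$;
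\item the smooth moduli space of stable bundles of rank $r$ and degree $0$;
\item the nilpotent cone in $\cM_L(r,0)$, for any $L$.
\end{enumerate}
\end{corollary}

In particular, no polynomial in the dimension bounds the torsion primes of these spaces.
Even after inverting $r!$, their cohomology cannot be assembled from torsion-free pieces by a perfect stratification, as it is in the coprime case.
We do not compute the Betti numbers.
Our method also needs $g$ or $\ell$ to grow with $r$, and we do not know what happens when both are fixed.

The idea of the proof is as follows.
Consider semistable deformations of an unstable bundle $L_1\oplus\dots\oplus L_r$ with $\deg L_i=d_i$.
They can be block diagonal only along subsets $J$ with $\sum_{i\in J}(d_i-\tau)=0$.
The integers $d_i$ cannot be recovered from a single deformed bundle, but they can be recovered from the characteristic classes of the family (\S\ref{sec:classes}).
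In this way the cohomology of the moduli space detects the combinatorics of zero-sum subsets.
We encode the group $A$ in this combinatorics.
There are exponentially many subsets to control, which at first gives classes of exponentially large degree.
To avoid this we construct a poset of bounded width with torsion $A$, and show that $O(r^2)$ subsets suffice for it (\S\ref{sec:posets}).

The term ``torsion explosion'' comes from Williamson's work on Schubert varieties \cite{Wil}.
The arrangement of zero-sum hyperplanes is known to contain all rational matroids as minors \cite{Kuh}, and arbitrary torsion is known to occur in orbit spaces of suitable torus actions \cite{AC}.
Our test spaces are polyhedral products, and Lemma \ref{lm:poly} is a cohomological form of the splitting in \cite{BBCG}.
The binary Moore complexes in \S\ref{sec:narrow}, and the idea of folding a complex without losing its torsion, are close to those of Newman \cite{New}.

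\section{Preliminaries}
We write $[r]=\{1,\dots,r\}$.
For $J\subset[r]$, we denote by $1_J$ its indicator vector and also the corresponding diagonal matrix.
Cohomology means sheaf cohomology.
Unless other coefficients are shown, they are $\La=\bZ_{(p)}$ for a prime $p>r\ge2$.

\subsection{Closed covers}
\label{sec:covers}
For closed subsets $Y_1,Y_2\subset Y$ there are natural products
$$H^*(Y,Y_1)\otimes H^*(Y,Y_2)\to H^*(Y,Y_1\cup Y_2),\qquad
H^*(Y,Y_1)\otimes H^*(Y\setminus Y_1)\to H^*(Y,Y_1).$$
The second one extends the $H^*(Y)$-module structure.

Let $Y=\bigcup Y_v$ be a closed cover indexed by the vertices of a finite simplicial complex $\cK$.
Assume that $\bigcap_{v\in\si}Y_v$ is empty unless $\si\in\cK$.
The Mayer--Vietoris resolution of the constant sheaf gives a map
$$\nu\colon H^*(\cK)\to H^*(Y),$$
natural with respect to maps of covered spaces.
It is an isomorphism if the intersections indexed by the simplices of $\cK$ are all contractible.

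\subsection{Equivariant cohomology}
Let a compact Lie group $G$ act on $Y$, freely outside a closed invariant subset $Y'$.
By the Vietoris--Begle theorem, pull-back gives
\begin{equation}
\label{eq:free}
H^*(Y/G,Y'/G)\simeq H^*_G(Y,Y').
\end{equation}

Let $K=PU(r)$.
We identify its diagonal torus with
$T=\{\operatorname{diag}(t_1,\dots,t_{r-1},1)\}\subset U(r)$.
For a $K$-space $Y$, the map of Borel constructions $Y_T\to Y_K$ is a bundle with fibre $K/T$.
The transfer $\trf\colon H_T^*(Y)\to H_K^*(Y)$ multiplies a class by the vertical Euler class and integrates along the fibre.
We have \cite{BM}
\begin{equation}
\label{eq:transfer}
\res\circ\trf=\sum_{w\in S_r}w^*.
\end{equation}
Indeed, on the pull-back of the bundle to $Y_T$, a generic element of $\operatorname{Lie}T$ defines a vertical vector field.
Its zeros are the sections indexed by $S_r$, and they have index one.

\subsection{Framed Higgs bundles}
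Let $\cM=\cM_L(r,d)$ and let $\cM'\subset\cM$ be the strictly semistable locus.
Fix a point $o\in X$.
By \cite[Thm.~4.10 and \S5]{Si1}, semistable Higgs bundles with a frame $E_o\simeq\bC^r$ have a fine moduli space $R$, which also classifies holomorphic families.
The map $R\to\cM$ is a good quotient by $GL_r$.
Closed orbits correspond to polystable Higgs bundles, and stabilizers are automorphism groups.
The universal bundle $\cE$ on $X\times R$ is $GL_r$-equivariant.

We will replace $R$ by its Kempf--Ness set.
As $R\to\cM$ is affine, there is a closed equivariant embedding $R\subset U\otimes\mathcal O_\cM(n)$ over $\cM$, for some representation $U$ of $PGL_r$ and some $n$.
Choose $K$-invariant Hermitian metrics and let $Z\subset R$ be the zero set of the fibrewise moment map.
The gradient flow of Neeman and Schwarz \cite{Nee,Schw} retracts $U$ onto the zero set of the moment map.
It preserves orbit closures and commutes with $K$ and with unit scalars, so it can be applied fibrewise.
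Their results give:
\begin{enumerate}
\item $Z$ is a $K$-equivariant deformation retract of $R$ over $\cM$;
\item $Z/K\to\cM$ is a homeomorphism;
\item for $z=(E,\vi)\in Z$, the algebra $\fa_z=\End(E,\vi)=\{\xi\in\gl_r\mid\xi z=0\}$ is closed under taking adjoints.
\end{enumerate}

Let $Z'\subset Z$ be the preimage of $\cM'$.
It is the locus where $\fa_z\ne\bC$, and $K$ acts freely on its complement.
Define closed $T$-invariant subsets
$$Z_J=\{z\in Z\mid 1_J\in\fa_z\},\qquad
Z''=\bigcup_{\emptyset\ne J\subsetneq[r]}Z_J\subset Z'.$$
For a given $z$, the sets $J$ with $z\in Z_J$ form a Boolean algebra.
For $J\subset[r-1]$, the space $Z_J$ is the fixed locus of the circle $T_J\subset T$ with cocharacter $1_J$.

Let $N$ be the sum of the nonzero $T$-weight spaces in $\End(\gl_r)$ and let $e\in H^*(BT)$ be its Euler class.
It is a product of fewer than $r^4$ linear forms.
These have coefficients in $\{0,\pm1,\pm2\}$, so they are nonzero modulo $p$.

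\begin{lemma}
\label{lm:extend}
There is a linear map $\lambda\colon H_T^*(Z'')\to H_T^*(Z')$ such that $\lambda(\beta)|_{Z''}=e^2\beta$.
\end{lemma}
\begin{proof}
The Hermitian form $\xi\mapsto|\xi z|^2$ defines an operator $\Xi_z\in\End(\gl_r)$ with kernel $\fa_z$.
It depends on $z\in Z$ continuously and equivariantly.
Suppose that $z\in Z'$ and that the $N$-component of $\Xi_z$ vanishes.
Then $\Xi_z$ commutes with $T$, so $\fa_z$ is $T$-stable.
Either $\fa_z$ consists of diagonal matrices, or it contains a matrix unit $E_{ij}$ and hence $E_{ij}E_{ij}^*=E_{ii}$.
Since $\fa_z\ne\bC$, we get $z\in Z''$ in both cases.

Thus $N$ has a nowhere vanishing equivariant section over $Z'\setminus Z''$, and $e$ annihilates $H_T^*(Z',Z'')$.
It follows that $e$ annihilates the kernel and the cokernel of $H_T^*(Z')\to H_T^*(Z'')$.
Define $\lambda(\beta)$ to be $e$ times any lift of $e\beta$.
\end{proof}

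\subsection{Polyhedral products}
\label{sec:poly}
Let $\De$ be a simplicial complex of dimension at most $h-1$, where $h\ge2$, with vertices contained in a finite set $I$.
We count the empty set as a simplex.
Given integers $a_i\ge1$ for $i\in I$, let $D=\sum a_i$ and define
\begin{gather*}
P=\bigl\{t\in[0,1]^I\bigm|\{i\mid t_i<1\}\in\De\bigr\},\qquad
S=\Bigl\{(z_i)\in\prod_{i\in I}\bC^{a_i+1}\Bigm|(|z_i|)_i\in P\Bigr\},\\
Y=S/U(1)^I,\qquad \bP=\prod_{i\in I}\bC\bP^{a_i}.
\end{gather*}
The space $S$ is a finite $U(1)^I$-CW complex.
Its cells have the form $U(1)^I/U(1)^\si\times(\text{$k$-disc})$ with $\si\in\De$ and $k\le h+2D$.

For a vertex $v$ of $\De$, let $P_v\subset P$ and $Y_v\subset Y$ be the loci where the $v$-th coordinate vanishes.
Put $P'=\bigcup P_v$ and $Y'=\bigcup Y_v$.
The cover $(P_v)$ has nerve $\De$.
Its nonempty intersections are star-shaped, and so is $P$.
Therefore
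$$H^{h-1}(\De)\simeq H^{h-1}(P')\simeq H^h(P,P').$$
The equivariant map
\begin{equation}
\label{eq:polar}
P\times\prod_iS^{2a_i+1}\to S,\qquad(t,z)\mapsto(t_iz_i)_i,
\end{equation}
induces a relative homeomorphism $(P,P')\times\bP\to(Y,Y')$.
Integration over $\bP$ then gives a map
\begin{equation}
\label{eq:int}
H^{h+2D}(Y,Y')\to H^h(P,P')\simeq H^{h-1}(\De).
\end{equation}

\begin{lemma}
\label{lm:poly}
The map \eqref{eq:int} factors through $H^{h+2D}(Y)$.
\end{lemma}
\begin{proof}
The space $Y$ lies in the product of the cones over the $\bC\bP^{a_i}$.
Sending $\bC\bP^{a_v}$ to a base point defines a map $\epsilon_v\colon Y\to Y$.
These maps are commuting idempotents and preserve every $Y_{v'}$.
As $\epsilon_v$ is the identity on $Y_v$, the idempotent $\epsilon=\prod_v(1-\epsilon_v^*)$ annihilates the cohomology of every intersection of the $Y_v$.
By Mayer--Vietoris it annihilates $H^*(Y')$.
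Hence $\epsilon H^*(Y,Y')\to\epsilon H^*(Y)$ is an isomorphism.
Since $a_v\ge1$, the map \eqref{eq:int} vanishes on the image of each $\epsilon_v^*$, so it is unchanged by composition with $\epsilon$.
\end{proof}

\section{Narrow posets}
\label{sec:posets}
In this section we encode a finite abelian group in a poset of bounded width.
Then we realize this poset by zero-sum subsets of $[r]$.

\subsection{Prescribed torsion}
\label{sec:narrow}

\begin{definition}
A \emph{layered poset} of height $h$ is a finite set
$$Q=Q_0\sqcup\dots\sqcup Q_{h+1},\qquad Q_0=\{\hat0\},\quad Q_{h+1}=\{\hat1\},$$
with nonempty layers, together with a set of arrows $x\to y$ going from $Q_j$ to $Q_{j+1}$.
All possible arrows from $\hat0$ and to $\hat1$ are required to be present.
We write $\rk x=j$ for $x\in Q_j$.
We put $x<y$ if $x\to y$ or $\rk y\ge\rk x+2$.
A \emph{path} is a sequence $\hat0=q_0\to q_1\to\dots\to q_{h+1}=\hat1$.
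\end{definition}

Let $\De(Q)$ be the order complex of $\bar Q=Q\setminus\{\hat0,\hat1\}$ and let
$H(Q)=H^{h-1}(\De(Q),\bZ)$, for $h\ge2$.
This group is generated by the paths.
Every path and every $1\le j\le h$ give a relation
\begin{equation}
\label{eq:rel}
\sum_{q_{j-1}\to q\to q_{j+1}}[q_1,\dots,q_{j-1},q,q_{j+1},\dots,q_h]=0,
\end{equation}
and these relations present $H(Q)$.

\begin{proposition}
\label{pr:narrow}
There is an absolute constant $b$ with the following property.
For every finite abelian group $A\ne0$ and every $h\ge b\log|A|$, there is a layered poset $Q$ of height $h$, with at most $b$ elements in each layer, such that $A$ is a direct summand of $H(Q)$.
\end{proposition}
\begin{proof}
\emph{A long thin complex.}
Let $m\ge2$ have binary digits $\varepsilon_0,\dots,\varepsilon_{k-1}$, starting with the leading one.
Take a path graph with vertices $0,\dots,k$ and attach two loops $\alpha_j,\beta_j$ at each vertex $j$.
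Attach $2k+2$ discs, with boundaries of bounded length, which impose the relations
$$\alpha_{j+1}=\alpha_j,\qquad \beta_{j+1}=2\beta_j+\varepsilon_j\alpha_j,\qquad \beta_0=0,\qquad\beta_k=0$$
in homology.
The resulting complex has $H_1=\bZ/m$ and $H_2=0$, hence $H^2=\bZ/m$.
Subdivide every cell into a bounded number of simplices, and take the disjoint union over the cyclic factors of $A$.
We obtain a $2$-dimensional simplicial complex $\Sigma$ with $H^2(\Sigma,\bZ)=A$.
Its vertices can be numbered $1,\dots,n$, with $n=O(\log|A|)$, so that adjacent vertices differ by at most an absolute constant $b_1$.

Let $\Pi$ be the layered poset of height $3$ formed by the faces of $\Sigma$, with arrows given by incidence.
Its paths are the flags of $\Sigma$, and $H(\Pi)=A$.

\emph{Product with a clock.}
Assume that $h-3\ge n$.
Let $C$ be the layered poset with layers numbered $0,\dots,h-3$, with two elements $t^+,t^-$ in each intermediate layer $t$, and with all possible arrows.
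We call the rank in $C$ the time.
The set $C\times\Pi$ becomes a layered poset of height $h$, where an arrow moves one coordinate along an arrow.
A path in it consists of a path in $C$, a flag $f$, and a shuffle of their steps.
Send this path to $[f]$, multiplied by the sign of the shuffle and by the product of the signs along the path in $C$.
This respects \eqref{eq:rel}: a relation involving two steps in $\Pi$ goes to a relation of $H(\Pi)$, and any other relation has two terms, which cancel.
We obtain a map
$$\rho\colon H(C\times\Pi)\to H(\Pi).$$
Let $\gamma(f,t)$ be the path that uses only the sign $+$ in $C$ and makes all four steps of $f$ at time $t$.
Its shuffle is even, so $\rho[\gamma(f,t)]=[f]$.

\emph{Folding.}
Call $(x,s)\in C\times\Pi$ \emph{far} if $s$ is a face of $\Sigma$ having a vertex $v$ with $|v-\rk x|>2b_1+1$.
Identify far elements $(x,s)$ and $(x,s')$ whenever $\dim s=\dim s'$.
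Let $\pi\colon C\times\Pi\to Q$ be the quotient, where the arrows of $Q$ are the images of arrows.
The layers of $Q$ have bounded size.

Let $f$ be a flag with vertex $v$.
Call a time $t$ \emph{close} to $f$ if $|t-v|\le b_1$.
If $x$ has a close time and $s$ is one of the three faces of $f$, then neither $(x,s)$ nor any element joined to it by an arrow is far.

Consider two consecutive steps $y\to y'\to y''$ of a path with flag $f$.
Assume that the times involved are close to $f$ and that at least one of the steps is in $\Pi$.
Then $y,y''$ are not far, and one of them has the form $(x,s)$ just described.
Therefore $\pi$ gives a bijection from the elements between $y$ and $y''$ to the elements between $\pi(y)$ and $\pi(y'')$.
So the corresponding relation \eqref{eq:rel} in $C\times\Pi$ remains a relation after applying $\pi$.

If $t$ and $t+1$ are close to $f$, then $\gamma(f,t)$ is transformed into $\gamma(f,t+1)$ by four such two-term relations.
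Hence $[\pi\gamma(f,t)]\in H(Q)$ is independent of the close time $t$.
The flags occurring in any one relation of $H(\Pi)$ have a common close time.
It follows that
$$\iota\colon H(\Pi)\to H(Q),\qquad[f]\mapsto[\pi\gamma(f,t)],$$
is well defined.
The pull-back $\pi^*$ sends a path to the sum of its preimages.
As $\gamma(f,t)$ contains no far elements, we get $\pi^*\iota[f]=[\gamma(f,t)]$.
Thus $\rho\pi^*\iota$ is the identity of $A$.
\end{proof}

\subsection{Set partitions}
\label{sec:partitions}
Fix $\tau\in\bQ\cap[0,1)$ with denominator $m$, and let $r$ be a large multiple of $m$.
From now on all implied constants depend only on $\tau$.
Define $h$ by
\begin{equation}
\label{eq:h}
h+1=\lfloor r/(2m4^b)\rfloor,
\end{equation}
and let $Q$ be a layered poset of height $h$ with at most $b$ elements in each layer.

A \emph{filter} is an upward closed subset of $Q$ that contains $\hat1$ but not $\hat0$.
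Its \emph{level} is the least rank of its elements.
A filter of level $j$ contains all elements of rank at least $j+2$.
So the number of filters of each level $1,\dots,h+1$ is between $1$ and $4^b$.
By \eqref{eq:h} we can choose a surjection $i\mapsto F_i$ from $[r]$ to the set of filters such that the sizes of the fibres are bounded, at least $2$, and divisible by $m$.
We arrange that $F_r=\{\hat1\}$.
Define
$$J_q=\{i\in[r]\mid q\in F_i\},\qquad B(q,q')=J_{q'}\setminus J_q\quad\text{for }q<q'.$$
The map $q\mapsto J_q$ is an embedding of posets.
We have $J_{\hat0}=\emptyset$, $J_{\hat1}=[r]$, and $\emptyset\ne J_q\subset[r-1]$ for $q\in\bar Q$.
Evaluating the vectors $1_{J_q}$, $q\in\bar Q$, on the principal filters gives a unitriangular matrix.
Hence they form part of a basis of $\bZ^{r-1}$.

A chain $\hat0=q_0<\dots<q_{k+1}=\hat1$ partitions $[r]$ into \emph{blocks} $B_j=B(q_j,q_{j+1})$, and $r$ lies in the last one.
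The blocks of a path have bounded size, since the filters occurring in $B_j$ have level $j-1$, $j$ or $j+1$.
Call $J\subset[r]$ \emph{tight} if $1_J$ is a rational linear combination of the vectors $1_{J_q}$, $q\in Q$.

\begin{lemma}
\label{lm:tight}
A set is tight if and only if it is a union of blocks of some chain.
If $B_0,\dots,B_h$ are the blocks of a path $(q_j)$, then:
\begin{enumerate}
\item $B_j$ has no proper nonempty tight subsets;
\item for $j\ge i+2$, the proper nonempty tight subsets of $B_i\cup B_j$ are $B_i$ and $B_j$;
\item the proper nonempty tight subsets of $B_{j-1}\cup B_j$ are $B(q_{j-1},q)$ and $B(q,q_{j+1})$, where $q_{j-1}\to q\to q_{j+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Unions of blocks of a chain are clearly tight.
Conversely, let $1_J=\sum c_q1_{J_q}$.
Then $\sum_{q\in F}c_q\in\{0,1\}$ for every filter $F$.
Suppose that $q,q'$ are incomparable, and let $F$ be the set of elements strictly above at least one of them.
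We get four filters by adding to $F$ any subset of $\{q,q'\}$.
The four sums can all lie in $\{0,1\}$ only if $c_qc_{q'}=0$.
So the support of $c$ is a chain, and $1_J$ is constant on its blocks.

The filters occurring in $B(x,y)$ are those between $\{z\mid z\ge y\}$ and $\{z\mid z\not\le x\}$.
Testing on these two filters shows that $B(x,y)\subset B(q,q')$ implies $q\le x<y\le q'$.
This proves (1) and (3).

Any two filters occurring in $B(x,y)$ are connected, through such filters, by adding or removing one element at a time.
For $j\ge i+2$, a filter occurring in $B_i$ contains both $q_{i+1}$ and $q_j$, while a filter occurring in $B_j$ contains neither.
So if $B(x,y)\subset B_i\cup B_j$, then $B(x,y)$ lies in one of the two blocks.
Now (2) follows from (1).
\end{proof}

Let $\cB$ be the family of all non-tight sets contained in the union of two blocks of some path.
There are $O(r)$ arrows in $Q$.
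Therefore
\begin{equation}
\label{eq:small}
|\cB|=O(r^2),\qquad |J|=O(1)\quad\text{for }J\in\cB.
\end{equation}
Let $\cK$ be the simplicial complex whose simplices are the families of nonempty subsets of $[r-1]$ that generate a Boolean algebra on $[r]$ disjoint from $\cB$.
The map $q\mapsto J_q$ identifies $\De(Q)$ with a subcomplex of $\cK$.
The complex $\cK$ is much larger than $\De(Q)$, as we excluded very few sets.
The next result shows that we excluded enough.

\begin{proposition}
\label{pr:section}
The restriction $H^{h-1}(\cK,\bZ)\to H(Q)$ has a section.
\end{proposition}
\begin{proof}
Let $\cK_0\subset\cK$ be the subcomplex of chains.
Cover both complexes by their full subcomplexes on the Boolean algebras disjoint from $\cB$.
These covers are closed under intersections.
Their nonempty members are cones, with apex the complement of the atom containing $r$.
By Mayer--Vietoris, $\cK$ and $\cK_0$ have the same cohomology, so we may work with $\cK_0$.

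A simplex of $\cK_0$ is an ordered partition of $[r]$, with $r$ in the last part, such that no union of parts lies in $\cB$.
Its cofaces are obtained by splitting one part into two.
If that part lies in the union of two blocks of a path, then both pieces have to be tight.

Take the blocks $B_0,\dots,B_h$ of a path and order them in any way with $B_h$ last.
By Lemma \ref{lm:tight}(1) this is a maximal simplex of $\cK_0$, so its indicator cochain is a cocycle.
We claim that its class vanishes unless the order is the standard one.

Let $j$ be the last position that is not occupied by $B_j$.
It is occupied by some $B_i$ with $i<j$, followed by $B_{j+1},\dots,B_h$.
Merge $B_i$ with the next block and take the coboundary of the resulting simplex.
By Lemma \ref{lm:tight}(1,2), this allows us to exchange the two blocks, changing the class only by a sign.
We repeat this until $B_i$ stands just before $B_h$.
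Now the coboundary has a single term, because $B_h$ must stay last.
This proves the claim.

Send each path to the class of its indicator cochain on $\cK_0$.
Consider the simplex obtained from a path by omitting $q_j$.
By Lemma \ref{lm:tight}(1,3), its coboundary in $\cK_0$ is, up to sign, the sum \eqref{eq:rel} plus terms in which two consecutive blocks of a path are exchanged.
These extra terms are cohomologous to zero by the claim.
So our map is well defined on $H(Q)$, and it is a section.
\end{proof}

\subsection{Degrees}
Given $d_1,\dots,d_r\in\bZ$, put $\theta(J)=\sum_{i\in J}(d_i-\tau)$.

\begin{lemma}
\label{lm:degrees}
There are distinct integers $d_i=O(r^2)$ such that $\theta(J)=0$ for all tight $J$ and $\theta(J)\ne0$ for all $J\in\cB$.
\end{lemma}
\begin{proof}
Let $\mathbf e_i$ be the standard basis of $\bZ^r$.
Let $\Gamma$ be the lattice generated by the vectors $\mathbf e_i-\mathbf e_j$ with $F_i=F_j$ and by the vectors
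$$\mathbf e_i+\mathbf e_j-\mathbf e_k-\mathbf e_l,\qquad F_i,F_j\text{ incomparable},\quad F_k=F_i\cup F_j,\quad F_l=F_i\cap F_j$$
(the relations of \cite{Hib}).
The levels of the filters in one generator differ by at most $3$.
So each coordinate occurs in a bounded number of generators.

A vector orthogonal to $\Gamma$ is a function $f$ on filters with $f(F)+f(F')=f(F\cup F')+f(F\cap F')$.
Equivalently, the increment of $f$ on adding an element $q$ to a filter depends only on $q$.
Thus $\Gamma^\perp$ is the span of the $1_{J_q}$.
It does not contain $1_J$ for $J\in\cB$.
Nor does it contain $\mathbf e_i-\mathbf e_j$ for $i\ne j$, as the fibres of $i\mapsto F_i$ have at least two elements.

Start with a vector in $\{0,1\}^r$ whose average on each fibre is $\tau$, and add an integer combination of the generators of $\Gamma$.
Then $\theta$ vanishes on tight sets.
The product $\prod_{J\in\cB}\theta(J)\prod_{i<j}(d_i-d_j)$ is a nonzero polynomial of degree $n=O(r^2)$ in the coefficients of the combination.
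So it is nonzero for some choice of coefficients in $\{0,\dots,n\}$.
\end{proof}

\section{Main result}

\subsection{Characteristic classes}
\label{sec:classes}
Let $\cE$ be a topological vector bundle of rank $r$ on $X\times W$, with a decomposition of $\cE|_{o\times W}$ into line bundles $\mathcal L_1,\dots,\mathcal L_r$.
Put $x_i=c_1(\mathcal L_i)$.
Write the K\"unneth decomposition
$$\chi(t)=\sum_k(-1)^kc_k(\cE)t^{r-k}=\chi_0+\chi_1+\chi_2,\qquad \chi_j\in H^j(X)\otimes H^*(W)[t].$$
Then $\chi_0=\prod_i(t-x_i)$.
Define
$$\Theta(t)=-\int_X\log\frac{\chi}{\chi_0}
=\int_X\Bigl(\frac{\chi_1^2}{2\chi_0^2}-\frac{\chi_2}{\chi_0}\Bigr)
=\frac{G(t)}{\chi_0(t)^2},\qquad G\in H^*(W)[t].$$
With $\eta_i(t)=\prod_{j\ne i}(t-x_j)$, define classes in $H^{6(r-1)}(W)$ by
$$\delta_i=\eta_i(x_i)^3,\qquad \kappa_i=G'(x_i)\eta_i(x_i)-2G(x_i)\eta_i'(x_i).$$
Formally, $\kappa_i/\delta_i$ is the residue of $\Theta$ at $t=x_i$.
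It plays the role of the degree of the $i$-th summand of $\cE$, although $\cE$ need not split.
Given distinct integers $d_1,\dots,d_r$ and $J\subset[r]$, put
$$u_J=\sum_{i\in J}(\kappa_i-\tau\delta_i)\prod_{j\in J\setminus\{i\}}\delta_j,\qquad
u_0=\prod_{i\ne j}(\kappa_i-d_j\delta_i).$$

\begin{lemma}
\label{lm:classes}
\begin{enumerate}
\item Assume that $\cE=\cE'\oplus\cE''$, where $\cE'$ has slope $\tau$ on the fibres.
Assume that the two summands restrict to $\bigoplus_{i\in J}\mathcal L_i$ and $\bigoplus_{i\notin J}\mathcal L_i$ on $o\times W$.
Then $u_J=0$.
\item Assume that $\cE=\bigoplus_iL_{w(i)}\boxtimes\mathcal L_i$, where $\deg L_i=d_i$ and $w\in S_r$.
If $w\ne1$, then $u_0=0$.
If $w=1$, then
\begin{equation}
\label{eq:values}
u_J=\theta(J)\prod_{i\in J}\delta_i,\qquad u_0=\prod_{i\ne j}(d_i-d_j)\delta_i.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
These are polynomial identities in the $x_i$ and the K\"unneth components of the Chern classes of the summands.
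So we can check them in the free graded-commutative $\La$-algebra on these classes, with the degrees of the summands set to their given values.
This algebra embeds into its localization at the differences $x_i-x_j$, where residues make sense.

In case (1) we have $\Theta=\Theta'+\Theta''$.
The poles of $\Theta'$ are among the $x_i$ with $i\in J$, and the poles of $\Theta''$ are among the others.
At infinity $\Theta'=\deg(\cE')\,t^{-1}+O(t^{-2})$.
Hence $\sum_{i\in J}\kappa_i/\delta_i=\deg\cE'=\tau|J|$.
In case (2) we have $\Theta=\sum_id_{w(i)}/(t-x_i)$, hence $\kappa_i=d_{w(i)}\delta_i$.
\end{proof}

The universal bundle gives classes $u_J,u_0\in H_T^*(R)$, with $x_r=0$.
Over $Z_J$ it splits into the eigenbundles of the circle $T_J$ or $T_{[r]\setminus J}$.
Their fibres are direct summands of semistable Higgs bundles, so they have slope $\tau=d/r$.
Therefore
\begin{equation}
\label{eq:vanish}
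u_J|_{Z_J}=0.
\end{equation}

\subsection{Test families}
We keep the notation of \S\ref{sec:partitions}, and put $\De=\De(Q)$ and $d=\tau r$.
Complete the cocharacters $1_{J_q}$, $q\in\bar Q$, to a basis indexed by a set $I\supset\bar Q$.
This identifies $T$ with $U(1)^I$.
Let $y_i\in H^2(BT)$, $i\in I$, be the dual basis.

Choose $d_i$ as in Lemma \ref{lm:degrees}; their sum is $d$.
Fix a line bundle $\xi$ of degree $d$ and line bundles $L_i$ of degrees $d_i$ with $\bigotimes L_i\simeq\xi$.
Let $T$ act diagonally on $E=\bigoplus L_i$.
Let $\cM^0\subset\cM$ be the locus of Higgs bundles with determinant $\xi$ and $\tr\vi=0$.

\begin{proposition}
\label{pr:test}
Assume that $r$ is large and $\max(g,\ell)\ge10r^4$.
Let $S$ be as in \S\ref{sec:poly}, with $h+2D\le5r^4$.
Then there is a $T$-equivariant map $s\colon S\to Z$, with image over $\cM^0$, such that the pull-back of $\cE$ is isomorphic to $E\times S$ as an equivariant topological bundle.
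\end{proposition}
\begin{proof}
We use a $T$-equivariant family of Higgs bundle structures on the smooth bundle $E$.
It is parametrized by a representation $V=\bigoplus_{i,j}V_{ij}$, where $V_{ij}$ has weight $x_i-x_j$.
For $B\subset[r]$, the subspace $V_B=\bigoplus_{i,j\in B}V_{ij}$ parametrizes structures on $E_B=\bigoplus_{i\in B}L_i$.
We will arrange that, for every tight $B$, the non-semistable locus has complex codimension at least $3r^4$ near the origin of $V_B$.

\emph{Case $g\ge3r^4$.}
Let $V_{ij}$ be the space of harmonic $(0,1)$-forms with values in $L_i\otimes L_j^{-1}$.
Associate to $v\in V$ the holomorphic structure $\bar\partial_E+v$ and the zero Higgs field.
The Kodaira--Spencer map of the family over $V_B$ is surjective near the origin.
In such a family, the bundles whose Harder--Narasimhan factors have ranks $r_i$ and slopes $\mu_1>\mu_2>\cdots$ form a submanifold of codimension
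$$\sum_{i<j}r_ir_j(\mu_i-\mu_j+g-1),$$
see \cite[\S7]{AB} and \cite[Ch.~15]{LP}.
This is at least $g$ unless the bundles are semistable.

\emph{Case $g<3r^4$.}
Then $\ell\ge10r^4$.
We keep the holomorphic structure of $E$ and let $V=H^0(\End E\otimes L)$ be the space of Higgs fields.
Put $n=r\max|d_i|=O(r^3)$.
All subsheaves of $E_B$ have degree at most $n$.
A non-semistable $\vi\in V_B$ preserves a subbundle $F\subset E_B$ of positive degree and of some rank $0<k<|B|$.

Such a subbundle is determined by its fibres at $2n+1$ fixed points.
Indeed, let $F'$ be another one with the same fibres.
Then $F\to E_B/F'$ vanishes at these points.
If its image were nonzero, it would have degree at least $-n$, as a quotient of $F$.
It would also have degree at most $n-(2n+1)$, as its twist by the points is a subsheaf of $E_B/F'$.
This is impossible.
Hence these subbundles form a family of dimension at most $(2n+1)k(|B|-k)$.

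On the other hand, evaluation of $V_B$ at $\ell-2g-2n$ distinct points is surjective.
So preserving a given $F$ imposes at least $(\ell-2g-2n)k(|B|-k)$ independent linear conditions on $\vi$.
The required codimension is at least $\ell-2g-4n-1\ge3r^4$.

\emph{Construction of the map.}
Let $V^\circ$ be the semistable locus in a small $T$-invariant ball around $0\in V$.
For $\si\in\De$, the fixed subspace of $U(1)^\si\subset T$ is $\prod V_B$, the product over the blocks $B$ of the chain $\si$.
All the $E_B$ have slope $\tau$.
So a point of this product is semistable exactly when all its components are.
The fixed locus of $U(1)^\si$ in $V^\circ$ is thus the complement, in a ball, of a closed analytic subset of codimension at least $3r^4$.
It is nonempty and $(6r^4-2)$-connected.
The cells of $S$ have isotropy groups $U(1)^\si$ and discs of dimension at most $5r^4$.
We can therefore construct an equivariant map $S\to V^\circ$ cell by cell.

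Compose it with $v\mapsto v-\frac1r\tr(v)\operatorname{id}$.
This preserves semistability, and the resulting Higgs bundles lie in $\cM^0$.
Frames of the fibres $L_{i,o}$ give an equivariant classifying map $S\to R$.
Finally, compose with the retraction $R\to Z$.
\end{proof}

\subsection{Proof of the main theorem}
We now prove Theorem \ref{th:intro} in a slightly stronger form.

\begin{theorem}[cf.\ Theorem \ref{th:intro}]
\label{th:main}
For every $\tau\in\bQ$ there are $c>1$ and $r_0$ with the following property.
Let $r\ge r_0$, $d=\tau r\in\bZ$ and $\max(g,\ell)\ge10r^4$.
Let $A$ be a finite abelian group whose order is at most $c^r$ and has no prime divisor smaller than $r^3$.
Then, for some $k\le5r^4$, the group $A$ is a direct summand of each of
$$H^k(\cM,\cM';\bZ),\qquad H^k(\cM,\bZ),\qquad H^k(\cM^0,\bZ).$$
\end{theorem}
\begin{proof}
Tensoring with a line bundle, we can assume that $0\le\tau<1$.
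We can also assume that $A\ne0$.
Define $h$ by \eqref{eq:h}.
If $c$ is close enough to $1$ and $r$ is large, then $h\ge b\log|A|$.
Take $Q$ from Proposition \ref{pr:narrow}, and let $\De$, $\cB$, $\cK$, $d_i$ and $y_i$ be as above.
Put $y=\prod_{i\in I}y_i$ and consider the homogeneous polynomial
$$\Psi=y\,e^2\prod_{i\ne j}(d_i-d_j)\delta_i\cdot\prod_{J\in\cB}\Bigl(\theta(J)\prod_{i\in J}\delta_i\Bigr)$$
in the variables $y_i$.
By \eqref{eq:small}, its degree $D$ is at most $2r^4+O(r^3)$.
Hence $k=h+2D\le5r^4$ for large $r$.

The three groups in the theorem are finitely generated.
So it is enough to fix a prime $p\ge r^3$ and to work with coefficients in $\La=\bZ_{(p)}$.
We will construct maps
\begin{equation}
\label{eq:goal}
H^{h-1}(\De)\xrightarrow{\ \Phi\ }H^k(\cM,\cM')\to H^k(\cM)\to H^k(\cM^0)\to H^{h-1}(\De)
\end{equation}
whose composite is multiplication by a unit.
This suffices, since $A\otimes\La$ is a direct summand of $H^{h-1}(\De)$.

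\emph{The first map.}
Let $Z_\cB=\bigcup_{J\in\cB}Z_J$.
By \eqref{eq:vanish}, each $u_J$ lifts to $H_T^*(Z'',Z_J)$.
Choose such lifts for $J\in\cB$ and let
$$\hat u\in H_T^*(Z'',Z_\cB)$$
be their product.
The sets $Z_J\setminus Z_\cB$, for the vertices $J$ of $\cK$, form a closed invariant cover of $Z''\setminus Z_\cB$.
Its nerve is contained in $\cK$, because the sets $J$ with $z\in Z_J$ form a Boolean algebra.
By \S\ref{sec:covers} we have a map
$$\nu\colon H^{h-1}(\cK)\to H_T^{h-1}(Z''\setminus Z_\cB).$$
Given $a\in H^{h-1}(\De)$, let $\tilde a\in H^{h-1}(\cK)$ be its image under the section of Proposition \ref{pr:section}.
Let $\beta(a)\in H_T^*(Z'')$ be the image of $\hat u\cdot\nu(\tilde a)\in H_T^*(Z'',Z_\cB)$.
Using Lemma \ref{lm:extend} and \eqref{eq:free}, define
$$\Phi(a)=\partial\trf\bigl(y\,u_0\,\lambda(\beta(a))\bigr)\in H_K^k(Z,Z')\simeq H^k(\cM,\cM'),$$
where $\partial\colon H_K^{k-1}(Z')\to H_K^k(Z,Z')$ is the connecting map.

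\emph{The last map.}
The numbers $d_i-d_j$ for $i\ne j$ and $m\theta(J)$ for $J\in\cB$ are nonzero integers of size $O(r^2)$.
For large $r$ they are units in $\La$, and so is $m$.
The remaining factors of $\Psi$ are linear forms that are nonzero modulo $p$.
So some monomial $\prod y_i^{a_i}$ occurs in $\Psi$ with a unit coefficient.
As $y$ divides $\Psi$, all $a_i$ are positive.
Form the spaces $P,S,Y,\bP$ of \S\ref{sec:poly} with these $a_i$.
Then
$$\int_\bP\Psi\in\La^\times.$$
Let $s\colon S\to Z$ be given by Proposition \ref{pr:test}.
The locus $z_q=0$ in $S$ is fixed by $T_{J_q}$, so $s$ maps it to $Z_{J_q}$.
Hence $s$ induces a map $\bar s\colon(Y,Y')\to(\cM,\cM')$ with image in $\cM^0$.
The last map in \eqref{eq:goal} is the pull-back to $H^k(Y)$, followed by the map of Lemma \ref{lm:poly}.

\emph{The composite.}
It remains to apply \eqref{eq:int} to $\bar s^*\Phi(a)$.
The torus $T$ acts freely on the source of \eqref{eq:polar}, with quotient $P\times\bP$.
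So $s$ gives a map $P\times\bP\to Z_T$ to the Borel construction, which restricts to
$$j\colon P'\times\bP\to Z''_T.$$
The pull-back of the universal bundle is $\bigoplus L_i\boxtimes\mathcal L_i$.
Therefore $j^*u_J$ and $j^*u_0$ are given by \eqref{eq:values}.

The map $j$ sends $P_q\times\bP$ to $(Z_{J_q})_T$.
Identify $H^{h-1}(\De)$ with $H^{h-1}(P')$.
By naturality of $\nu$, the class $j^*\nu(\tilde a)$ is the restriction of $a\otimes1$ to the complement of $j^{-1}((Z_\cB)_T)$.
Since $a\otimes1$ is defined on all of $P'\times\bP$, it follows that
$$j^*\beta(a)=a\otimes\prod_{J\in\cB}\Bigl(\theta(J)\prod_{i\in J}\delta_i\Bigr).$$

An element $w\in S_r$ acts on $Z_T$ by permuting the lines $\mathcal L_i$, and by tensoring $\cE$ with a line bundle from the base so that the last line stays trivial.
Thus the family classified by $w\circ j$ is again a sum of line bundles, with the degrees $d_i$ permuted.
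By Lemma \ref{lm:classes}(2), we have $j^*w^*u_0=0$ for $w\ne1$.
Only the term $w=1$ in \eqref{eq:transfer} survives, and we obtain
$$j^*\res\trf\bigl(y\,u_0\,\lambda(\beta(a))\bigr)=j^*\bigl(y\,u_0\,e^2\beta(a)\bigr)=a\otimes\Psi.$$
Connecting maps commute with pull-backs.
So $\Phi(a)$ pulls back to $\partial a\otimes\Psi$ on $(P,P')\times\bP$, and the composite \eqref{eq:goal} is multiplication by the unit $\pm\int_\bP\Psi$.
\end{proof}

\subsection{Alternative formulations}
\label{sec:alt}
We deduce Corollary \ref{cor:intro} by taking $\tau=0$, $\xi=\mathcal O_X$ and $A=\bZ/p$ in Theorem \ref{th:main}.

\begin{proof}[Proof of Corollary \ref{cor:intro}]
(1) For $\ell<0$, the spaces $\cM$ and $\cM^0$ are homeomorphic to $\Hom(\pi_1(X),G)/G$ for $G=U(r)$ and $SU(r)$, respectively \cite{NS}.
For $L=\omega_X$, they are homeomorphic to the character varieties for $GL_r(\bC)$ and $SL_r(\bC)$ \cite{Si2}.

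(2) For $\ell<0$ the space $\cM$ is compact.
So $H^k(\cM,\cM';\bZ)$ is the compactly supported cohomology of the stable locus.
This locus is a complex manifold, and the claim follows from Poincar\'e duality and the universal coefficient theorem.

(3) The Hitchin map is proper \cite{Nit} and equivariant for a $\bC^*$-action that contracts its base to the origin.
Hence $\cM$ has the same integral cohomology as the fibre over the origin, which is the nilpotent cone.
\end{proof}

For $g=10r^4$ the moduli space of bundles has dimension at most $10r^6$.
So every sufficiently large prime $p$ is a torsion prime of a moduli space of semistable bundles of rank $O(\log p)$ and dimension $O(\log^6p)$.

\end{document}
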